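\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\sH{{\mathfrak H}} \def\sK{{\mathfrak K}} \def\sL{{\mathfrak L}}
\def\dC{{\mathbb C}} \def\dR{{\mathbb R}} \def\dZ{{\mathbb Z}}
\def\bB{\boldsymbol{B}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\mul}{mul}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\RE}{\mathfrak{re}}
\DeclareMathOperator{\IM}{\mathfrak{im}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\hoplus}{\mathbin{\widehat{\oplus}}}
\renewcommand{\labelenumi}{\rm (\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
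\numberwithin{equation}{section}

\begin{document}

\title[Distance to normal relations]
{Domain tight relations \\ and their distance to normal relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a closed linear relation in a separable Hilbert space with
$\dom A=\dom A^*$. The distance from $A$ to the normal relations is
determined, up to absolute constants, by two numbers: the best constant
in a trace inequality for the self-commutator of $A$, and a radius which
measures the index obstruction. This characterizes the bounded
perturbations of normal relations. Lin's theorem on almost commuting
operators, and the theorem of Brown, Douglas, and Fillmore on compact
perturbations of normal operators, are obtained for unbounded operators.
The main tool is an orthogonal componentwise decomposition of $A$, modulo
a bounded operator, into bounded components. As an application it is
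shown, without any assumption of periodicity, that an exponentially
localized projection in the plane has an exponentially localized Wannier
basis if and only if its Chern marker vanishes. This proves the existence
part of the localization dichotomy conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Some background}

Let $A$ be a linear relation in a Hilbert space $\sH$, that is, a linear
subspace of $\sH\times\sH$. Following Hassi, de Snoo, and Szafraniec
\cite{HSS}, $A$ is called \textit{domain tight} if $\dom A=\dom A^*$. It
is proved in \cite{HSS} that a closed domain tight relation is the
orthogonal sum of a densely defined operator and a purely multivalued
relation, and that it has the \textit{Cartesian decomposition}
\[
 A=\RE A+\I\IM A,\qquad
 \RE A=\tfrac12(A+A^*),\quad \IM A=\tfrac1{2\I}(A-A^*).
\]
The notion is modelled on normal relations. For these the components of
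the Cartesian decomposition have strongly commuting selfadjoint closures,
so that the spectral theorem is available. In general the components are
merely symmetric. The purpose of this paper is to determine how far a
domain tight relation is from being normal, as measured by
\begin{equation}\label{dist}
 d(A)=\inf\{\,\|B\|\,;\ B\in\bB(\sH),\ A-B \text{ is normal}\,\}
 \in[0,\infty].
\end{equation}
Here $\bB(\sH)$ stands for the bounded everywhere defined operators. Three
examples may serve to explain the problem.

The first example shows that domain tightness is the natural hypothesis.

\begin{example}
Let $N$ be a normal relation, let $B\in\bB(\sH)$, and let $A=N+B$. Then
$A$ is closed and $A^*=N^*+B^*$, so that $A$ is domain tight. Thus $d(A)$
can be finite only for closed domain tight relations.
\end{example}

The second example shows that there is an obstruction, even when the
components of the Cartesian decomposition have a bounded commutator.

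\begin{example}\label{creation}
Let $(e_n)_{n\ge0}$ be an orthonormal basis and let $A_+$ be the closure of
the \textit{creation operator} $e_n\mapsto\sqrt{n+1}\,e_{n+1}$. Then $A_+$
is domain tight and $A_+^*A_+-A_+A_+^*\subset I$. Its real and imaginary
parts are multiples of the operators of position and momentum. Every
bounded perturbation of $A_+$ is a Fredholm operator of index $-1$, and so
$d(A_+)=\infty$. On the other hand, Haagerup and R{\o}rdam \cite{HR} proved
that the orthogonal sum of infinitely many copies of $A_+$ is a bounded
perturbation of a normal operator.
\end{example}

The third example comes from the theory of insulators.

\begin{example}\label{compress}
Let $Z$ be multiplication by $x_1+\I x_2$ in $L^2(\dR^2)$ and let $P$ be an
orthogonal projection whose integral kernel decays exponentially away from
the diagonal. The compression of $Z$ to $\ran P$ is closed and domain
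tight. If it is a bounded perturbation of a normal operator, then $\ran P$
has an orthonormal basis of functions which are concentrated near points of
the plane. Such bases are known as generalized Wannier bases.
\end{example}

\subsection{Normal approximation of relations}

It is convenient to begin with bounded operators. Lin \cite{Lin} proved that
a matrix of norm at most $1$ with a small self-commutator is close to a normal
matrix, uniformly in the dimension; see also \cite{FR}. The strongest form
of this result is due to Kachkovskiy and Safarov \cite{KS}. For
$A\in\bB(\sH)$ it reads
\begin{equation}\label{KSintro}
 d(A)\le C\bigl(\delta(A)+\iota(A)\bigr),\qquad
 \delta(A)=\|A^*A-AA^*\|^{1/2},
\end{equation}
where $C$ is an absolute constant and $\iota(A)$ is the supremum of the
distances from $A-\lambda$, $\lambda\in\dC$, to the invertible operators.

The first result of the present paper is that \eqref{KSintro} holds for
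every closed domain tight relation, with the definitions of $\delta(A)$ and
$\iota(A)$ in Section~\ref{prel}; see Theorem~\ref{lin}. It contains the
theorem of Haagerup and R{\o}rdam, apart from the value of the constant. The
estimate does not follow by passing to a limit in \eqref{KSintro}, since the
normal approximants of the truncations of $A$ need not converge. Instead,
$A$ is cut along a sequence of circles into bounded components, with an error
which does not depend on the radii. The theorem of \cite{KS} is the one deep
result on which the proof rests, and it is used twice: to produce the cuts, and
to approximate the components.

The inequality \eqref{KSintro} cannot be reversed: $\delta(A)$ may be
infinite while $d(A)$ is arbitrarily small. The second result removes this
defect. Let $\kappa(A)$ be the infimum of all $\varepsilon>0$ such that
\[
 \bigl|\tr\bigl(D(A^*A-AA^*)\bigr)\bigr|
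 \le\varepsilon\|AD-DA\|_1+\varepsilon^2\|D\|_1
\]
for all selfadjoint $D$ of finite rank with $\ran D\subset\dom A$. Then
\begin{equation}\label{mainintro}
 \max\bigl\{\tfrac12\kappa(A),\iota(A)\bigr\}\le d(A)
 \le C\bigl(\kappa(A)+\iota(A)\bigr);
\end{equation}
see Theorem~\ref{main}. In particular, this is an intrinsic description of
all bounded perturbations of normal relations. The two-sided estimate
\eqref{mainintro} appears to be new even for matrices, where $\iota(A)=0$
and where $\kappa(A)$ is determined by a convex feasibility problem.

The third result concerns compact perturbations. Brown, Douglas, and Fillmore
\cite{BDF} proved that a bounded operator with a compact self-commutator is
the sum of a normal and a compact operator precisely when its index function
vanishes. Proofs via almost commuting matrices were given in \cite{BD},
\cite{FR2}. Theorem~\ref{bdf} establishes the same statement for all closed
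domain tight relations.

The fourth result concerns Example~\ref{compress}. For periodic projections
in the plane there is a dichotomy: either the Chern number is zero and there
is an exponentially localized Wannier basis, or every periodic Wannier basis
has an infinite second moment; see \cite{MPPT}. For nonperiodic projections
Marcelli, Moscolari, and Panati \cite{MMP} conjectured the equivalence of the
following properties:
\begin{enumerate}
\item[(a)] there is an exponentially localized Wannier basis;
\item[(b)] there is a Wannier basis with uniformly bounded second moments;
\item[(c)] the Chern marker exists and is zero.
\end{enumerate}
That sufficient localization implies (c) is shown in \cite{MMP}, and Lu and
Stubbs \cite{LS} proved that moments of any order larger than $2$ suffice;
see also \cite{LT}. In the opposite direction, localized bases have been
constructed in one dimension \cite{NN}, and in the plane under an additional
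spectral hypothesis \cite{LSW}. Hastings and Loring \cite{HL} connected the
problem, for finite systems, with Lin's theorem. Theorem~\ref{dich} proves
that (c) implies (a). It is also observed that, by a theorem of Bourgain
\cite{Bo}, (b) does not imply (c). Thus the conjectured equivalence holds for
moments of every order larger than $2$, and it fails for order $2$.

\subsection{Brief description}

Section~\ref{prel} introduces the numbers $\delta(A)$ and $\iota(A)$ and
collects some facts from perturbation theory. The decomposition into bounded
components is constructed in Section~\ref{comp}. The estimate
\eqref{mainintro} and its consequences for Cartesian decompositions are the
subject of Section~\ref{formula}. Compact perturbations are treated in
Section~\ref{compact}, and Wannier bases in Section~\ref{wannier}.

\section{Preliminaries}\label{prel}

All Hilbert spaces are complex and separable. Until the end of
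Section~\ref{compact} the letter $C$ denotes a positive absolute constant,
whose value may change from one occurrence to the next. The trace norm and
the Hilbert--Schmidt norm are denoted by $\|\cdot\|_1$ and $\|\cdot\|_2$.

\subsection{Domain tight relations and their operator parts}\label{oppart}

Let $A$ be a closed domain tight relation in $\sH$. According to
\cite[Section~4]{HSS},
\[
 A=A_{\rm op}\hoplus A_{\rm mul},\qquad A_{\rm mul}=\{0\}\times\mul A,
\]
where $\hoplus$ is the componentwise orthogonal sum and $A_{\rm op}$ is a
closed densely defined domain tight operator in $\sH\ominus\mul A$. The
relation $A$ is normal if and only if $A_{\rm op}$ is a normal operator. For
$B\in\bB(\sH)$ the operator part of $A-B$ is $A_{\rm op}-B_0$, where $B_0$
is the compression of $B$ to $\sH\ominus\mul A$. Hence $d(A)=d(A_{\rm op})$.
The self-commutator of $A$, and the numbers $\delta(A)$, $\iota(A)$,
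$\kappa(A)$, are by definition those of $A_{\rm op}$. In all proofs it may
therefore be assumed that $A$ is an operator.

For a closed domain tight operator $A$ let $\delta(A)$ be the smallest
$\delta\in[0,\infty]$ with
\[
 \bigl|\,\|Af\|^2-\|A^*f\|^2\bigr|\le\delta^2\|f\|^2,\qquad
 0\ne f\in\dom A.
\]
Thus $\delta(A)=0$ means that $A$ is normal. If $\delta(A)<\infty$, then the
form $\|Af\|^2-\|A^*f\|^2$ is represented by a selfadjoint $K\in\bB(\sH)$,
the \textit{self-commutator} of $A$. The representation theorem for closed
forms then gives $\dom A^*A=\dom AA^*$ and $A^*A=AA^*+K$.

\subsection{The index radius}

Let $S$ be a closed densely defined operator. For $r>0$ let
$n(S,r)\in\{0,1,\dots,\infty\}$ be the dimension of the spectral subspace of
$|S|$ for the interval $[0,r)$. Define
\[
 j(S)=\sup\{\,r>0\,;\ n(S,r)\ne n(S^*,r)\,\},\qquad
 \iota(S)=\sup_{\lambda\in\dC}j(S-\lambda),
\]
with $\sup\emptyset=0$. The number $\iota(S)$ will be called the
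\textit{index radius} of $S$. For bounded $S$ the number $j(S)$ is the
distance to the invertible operators; cf.\ \cite{Bou}. The properties needed
below are as follows. The stability of the index of semi-Fredholm operators
under small and under compact perturbations \cite[Section~IV.5]{Ka} will be
used freely.

\begin{lemma}\label{index}
Let $S$ be a closed densely defined operator in $\sH$. Then
\begin{enumerate}
\item $n(S,r)<\infty$ if and only if $\|Sf\|\ge r\|f\|$ on a subspace of
finite codimension in $\dom S$, and in this case $S$ is semi-Fredholm;
\item $n(S,r)\ne n(S^*,r)$ if and only if $\dim\ker S\ne\dim\ker S^*$ and
one of $n(S,r)$, $n(S^*,r)$ is finite;
\item $j(S)\le j(S+B)+\|B\|$ for every $B\in\bB(\sH)$;
\item $j(S\hoplus S')\ge\min\{j(S),m\}$ if $S'$ has an everywhere defined
inverse of norm at most $1/m$;
\item if $S\in\bB(\sH)$, then its distance to the invertible operators is at
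most $j(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is a consequence of the spectral theorem for $|S|$.

(ii) The parts of $|S|$ and $|S^*|$ orthogonal to their kernels are unitarily
equivalent. Hence $n(S,r)=\dim\ker S+m$ and $n(S^*,r)=\dim\ker S^*+m$, with
the same $m\in\{0,1,\dots,\infty\}$. This gives the assertion.

(iii) Let $\|B\|<r<j(S)$. By (ii), passing to adjoints if necessary,
$n(S,r)<\infty$ and $\ind S\ne0$. By (i), $n(S+tB,r-\|B\|)<\infty$ for
$0\le t\le1$. So these operators are semi-Fredholm, and they all have the same
index. Now (ii) shows that $j(S+B)\ge r-\|B\|$.

(iv) For $r\le m$ one has $n(S',r)=n(S'^*,r)=0$.

(v) Let $r>j(S)$. The spectral subspaces of $|S|$ and $|S^*|$ for $[0,r)$ have
equal dimensions, and $S$ maps the orthogonal complement of the first one
bijectively onto that of the second one. On the first subspace replace $S$ by
$\varepsilon$ times a unitary mapping onto the second one. The result is
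invertible and differs from $S$ by at most $r+\varepsilon$.
\end{proof}

By (i) and (ii), $n(S,r)\ne n(S^*,r)$ for all $r\in(0,j(S))$, and $j(S)>0$ if
and only if $S$ is semi-Fredholm with a nonzero index. In particular $j(S)=0$
when $S$ is normal or boundedly invertible. It follows from (iii) that
\begin{equation}\label{iotalip}
 \iota(S)\le\iota(S+B)+\|B\|,\qquad B\in\bB(\sH).
\end{equation}

\subsection{The bounded case}

Kachkovskiy and Safarov \cite{KS} proved that for every bounded operator $S$
there is a bounded normal operator $N$ with
\[
 \|S-N\|\le C\Bigl(\|S^*S-SS^*\|^{1/2}
 +\sup_{\lambda\in\dC}\dist\bigl(S-\lambda,GL(\sH)\bigr)\Bigr),
\]
where $GL(\sH)$ is the group of invertible operators. By
Lemma~\ref{index}\,(v) this has the following consequence.

\begin{theorem}[\cite{KS}]\label{KS}
Let $S\in\bB(\sH)$. Then there is a normal $N\in\bB(\sH)$ such that
$\|S-N\|\le C(\delta(S)+\iota(S))$. If $\dim\sH<\infty$, then $\iota(S)=0$.
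\end{theorem}

\subsection{Some auxiliary results}

The next lemma is standard; its first part is of the type studied by Davis and
Kahan \cite{DK}.

\begin{lemma}\label{aux}
Let $T_1$ and $T_2$ be nonnegative selfadjoint operators with spectral measures
$E_1$ and $E_2$, and let $T_1=T_2+K$ with $K\in\bB(\sH)$.
\begin{enumerate}
\item If $0\le a<b$ and $G=E_1((b,\infty))E_2([0,a])$, then
\[
 \|G\|\le\frac{\|K\|}{b-a},\qquad
 \|T_1^{1/2}G\|\le\frac{\sqrt b\,\|K\|}{b-a}.
\]
\item If $\varphi$ is smooth on $[0,\infty)$ and constant near $\infty$, then
there is a constant $c_\varphi$, depending only on $\varphi$, such that
\[
 \|\varphi(T_1/R^2)-\varphi(T_2/R^2)\|\le c_\varphi\|K\|/R^2,\qquad R>0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) One has $T_1G=GT_2E_2([0,a])+E_1((b,\infty))KE_2([0,a])$. Therefore
\[
 b\|G\|\le\|T_1G\|\le a\|G\|+\|K\|.
\]
This gives the first estimate, and also $\|T_1G\|\le b\|K\|/(b-a)$. The second
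estimate follows from $\|T_1^{1/2}G\|\le b^{-1/2}\|T_1G\|$.

(ii) Up to an additive constant, $\varphi$ extends to a smooth function with
compact support in $\dR$. Apply Fourier inversion and the inequality
$\|e^{\I tT_1}-e^{\I tT_2}\|\le|t|\,\|K\|$.
\end{proof}

\section{Componentwise decompositions modulo bounded operators}\label{comp}

In the first two subsections $A$ is a closed domain tight operator in $\sH$
which is normalized by
\begin{equation}\label{normal}
 \delta(A)\le1,\qquad \iota(A)\le1.
\end{equation}
Observe that $A^*$ satisfies the same conditions. The spectral projections of
$|A|$ and $|A^*|$ for $[0,r]$ are denoted by $F(r)$ and $F_*(r)$. Recall that
$\psi(|A^*|)A\subset A\psi(|A|)$ for bounded Borel functions $\psi$, and
likewise with $A$ and $A^*$ interchanged. Hence Lemma~\ref{aux}\,(i), applied
to $A^*A$ and $AA^*$, gives for $s\ge2r>0$
\begin{equation}\label{far}
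\begin{split}
 \|(I-F(s))AF(r)\|&\le r\,\|(I-F(s))F_*(r)\|\le2/s,\\
 \|(I-F(s))A^*F(r)\|&=\bigl\|\,|A^*|(I-F_*(s))F(r)\bigr\|\le2/s.
\end{split}
\end{equation}

\subsection{Truncations}

Fix a smooth function $g:[0,\infty)\to(0,1]$ such that $g=1$ on $[0,8]$, the
function $xg(x)$ is nondecreasing, and $xg(x)=9$ for $x\ge10$. For $R\ge1$
define
\[
 A_R=A\,g(|A|/R)\in\bB(\sH).
\]
Then $\|A_R\|\le9R$ and $(A_R)^*=A^*g(|A^*|/R)$. The truncation distorts $A$
outside the disc of radius $8R$. In order that this region play no role in the
index radius, it will be filled with essential spectrum. Let $N_R$ be
multiplication by $z$ in $\sK=L^2(\{z\in\dC;\,4R<|z|<9R\})$, and put
\[
 S=A_R\hoplus N_R\in\bB(\sH\oplus\sK).
\]

\begin{lemma}\label{trunc}
Let $A$ satisfy \eqref{normal} and let $R\ge1$. Then $\delta(S)\le C$ and
$\iota(S)\le C$.
\end{lemma}

\begin{proof}
With $h(x)=xg(\sqrt x)^2$ one has
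\[
 (A_R)^*A_R=R^2h(A^*A/R^2),\qquad A_R(A_R)^*=R^2h(AA^*/R^2).
\]
Thus $\delta(S)=\delta(A_R)\le C$ by Lemma~\ref{aux}\,(ii).

Now let $\lambda\in\dC$ and $0<r<j(S-\lambda)$. It has to be shown that
$r\le C$. Since $N_R$ is normal, it follows that $n(N_R-\lambda,r)<\infty$ and
\begin{equation}\label{neq}
 n(A_R-\lambda,r)\ne n((A_R-\lambda)^*,r).
\end{equation}
The first fact means that the open disc with centre $\lambda$ and radius $r$
does not meet the annulus $4R<|z|<9R$. By \eqref{neq}, $\lambda$ belongs to the
spectrum of $A_R$, so that $|\lambda|\le9R$. Consequently
\[
 |\lambda|+r\le4R.
\]
Replacing $A$ by $A^*$ if necessary, it may be assumed that
$n(A_R-\lambda,r)<\infty$ and $\ind(A_R-\lambda)\ne0$. Consider the norm
continuous family
\[
 S_t=A_R-\lambda\bigl((1-t)I+t\,g(|A|/R)\bigr),\qquad 0\le t\le1,
\]
for which $S_0=A_R-\lambda$ and $S_1=(A-\lambda)g(|A|/R)$.

Fix real smooth functions $\chi_1,\chi_2$ on $[0,\infty)$ with
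$\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ on $[0,6]$ and $\chi_2=1$ on
$[8,\infty)$. Write $J_l=\chi_l(|A|/R)$. By Lemma~\ref{aux}\,(ii),
\[
 \|S_tJ_l-J_lS_t\|
 =\bigl\|\bigl(\chi_l(|A^*|/R)-\chi_l(|A|/R)\bigr)A_R\bigr\|\le C/R\le C.
\]
Furthermore $S_tJ_1=(A_R-\lambda)J_1$. Hence $\|S_tJ_1f\|\ge r\|J_1f\|$ for all
$f$ in a subspace $\sL$ of finite codimension in $\sH$. For every $f\in\sH$,
\[
 \|S_tJ_2f\|\ge(6R-|\lambda|)\|J_2f\|\ge\tfrac r2\|J_2f\|.
\]
Since $J_1^2+J_2^2=I$, there is an absolute constant $C_1$ such that for
$f\in\sL$
\begin{equation}\label{lower}
 \|S_tf\|\ge\bigl(\|S_tJ_1f\|^2+\|S_tJ_2f\|^2\bigr)^{1/2}-C_1\|f\|
 \ge\bigl(\tfrac r2-C_1\bigr)\|f\|.
\end{equation}

Assume that $r>2C_1$. Then all $S_t$ are semi-Fredholm, so that
$\ind S_1=\ind S_0\ne0$. The contraction $g(|A|/R)$ maps $\sH$ bijectively onto
$\dom A$. Therefore \eqref{lower} with $t=1$ gives
$n(A-\lambda,r/2-C_1)<\infty$, and $\ind(A-\lambda)=\ind S_1\ne0$. By
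Lemma~\ref{index}\,(ii) this implies $r/2-C_1\le\iota(A)\le1$.
\end{proof}

\subsection{Almost reducing projections}

The spectral projections $F(R)$ do not in general commute with $A$ up to an
error which is bounded in $R$. The following proposition provides a substitute.

\begin{proposition}\label{cut}
There is an absolute constant $R_0\ge1$ with the following property. Let $A$
satisfy \eqref{normal} and let $R\ge R_0$. Then there is an orthogonal
projection $P$ in $\sH$ such that
\begin{enumerate}
\item $F(R/2)\le P\le F(2R)$;
\item $\|APf-PAf\|\le C\|f\|$ for $f\in\dom A$;
\item $\|AP\|\le R+C$;
\item $\|Af\|\ge(R-C)\|f\|$ for $f\in\dom A\cap\ker P$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{trunc} and Theorem~\ref{KS} there is a bounded normal operator $N$
in $\sH\oplus\sK$ with $\|S-N\|\le C$. Then $\|S^*S-N^*N\|\le CR$. Let $P'$ be
the spectral projection of $N^*N$ for $[0,R^2]$; it commutes with $N$. The
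spectral projections of $S^*S$ for $[0,R^2/4]$ and $[0,4R^2]$ are
\[
 G_1=F(R/2)\hoplus0,\qquad G_2=F(2R)\hoplus0.
\]
Lemma~\ref{aux}\,(i) gives
\[
 \|(I-P')G_1\|\le C/R,\qquad \|(I-G_2)P'\|\le C/R.
\]
Hence the selfadjoint operator $P''=G_1+(G_2-G_1)P'(G_2-G_1)$ satisfies
$\|P''-P'\|\le C/R$, and its spectrum lies within $C/R$ of $\{0,1\}$. Choose
$R_0$ so that this last quantity is less than $1/2$, and let $P$ be the spectral
projection of $P''$ for $(1/2,\infty)$. Then
\[
 G_1\le P\le G_2,\qquad \|P-P'\|\le C/R.
\]
In particular, $P$ may be viewed as a projection in $\sH$, and (i) holds.

Since $\|S\|\le9R$, one obtains
\[
 \|SP-PS\|\le C,\qquad \|SP\|\le\|NP'\|+C\le R+C.
\]
By (i), $AP=A_RP$, which proves (iii). Moreover, by \eqref{far},
\[
 \|(A^*-(A_R)^*)P\|\le\bigl\|\,|A^*|(I-F_*(8R))F(2R)\bigr\|\le1.
\]
So $PA$ and $PA_R$ differ by an operator of norm at most $1$, and (ii) follows.
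Finally, if $f\in\dom A$ and $Pf=0$, then $\|P'f\|\le(C/R)\|f\|$ and
\[
 \|Af\|\ge\|A_Rf\|\ge\|Nf\|-C\|f\|\ge R\|(I-P')f\|-C\|f\|\ge(R-C)\|f\|.
\]
This proves (iv).
\end{proof}

\subsection{Decomposition into bounded components}

\begin{theorem}\label{decomp}
Let $A$ be a closed domain tight relation in a Hilbert space $\sH$ with
$0<\varepsilon=\delta(A)+\iota(A)<\infty$. Then there are an orthogonal
decomposition $\sH\ominus\mul A=\bigoplus_{k\ge1}\sH_k$, operators
$A_k\in\bB(\sH_k)$, and an operator $B\in\bB(\sH)$, such that
\[
 A=\Bigl(\bigoplus_{k\ge1}A_k\hoplus A_{\rm mul}\Bigr)+B,
\]
and
\[
 \|B\|\le C\varepsilon,\qquad \delta(A_k)\le C\varepsilon,\qquad
 \iota(A_k)\le C\varepsilon,\qquad k\ge1.
\]
\end{theorem}

\begin{proof}
It may be assumed that $A$ is an operator and, by homogeneity, that
$\varepsilon=1$. Let $R_1\ge R_0$ be an absolute constant to be fixed below, and
put $R_k=8^{k-1}R_1$. Let $P_k$ be the projection from Proposition~\ref{cut} with
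$R=R_k$. By (i) of that proposition the $P_k$ increase, and
$\bigcup_k\ran P_k=\bigcup_r\ran F(r)$ is a core for $A$. Put $P_0=0$ and
\[
 Q_k=P_k-P_{k-1},\qquad \sH_k=\ran Q_k,\qquad A_k=Q_kA|_{\sH_k}.
\]

\emph{Step 1: the off-diagonal part.} By Proposition~\ref{cut}\,(ii) the entries
$Q_{k+1}AQ_k$ and $Q_kAQ_{k+1}$ have norm at most $C$. If $l\ge k+2$, then
$Q_k\le F(2R_k)$, $Q_l\le I-F(R_{l-1}/2)$, and $R_{l-1}/2\ge4R_k$. Hence
\eqref{far} gives
\[
 \|Q_lAQ_k\|+\|Q_kAQ_l\|\le 8/R_{l-1},\qquad l\ge k+2.
\]
These bounds are summable over $k$ and $l$. Therefore the entries $Q_lAQ_k$,
$l\ne k$, define an operator $B$ with $\|B\|\le C$. The closed operators $A$ and
$\bigoplus A_k+B$ agree on a common core, and so they are equal.

\emph{Step 2: the self-commutators.} For $f\in\sH_k$ the vectors $Bf$ and $B^*f$
are orthogonal to $\sH_k$. Thus
\begin{equation}\label{blockcomm}
 \|A_kf\|^2-\|A_k^*f\|^2=\|Af\|^2-\|A^*f\|^2-\|Bf\|^2+\|B^*f\|^2,
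\end{equation}
which shows that $\delta(A_k)\le C$.

\emph{Step 3: the spectra.} By Proposition~\ref{cut}\,(iii), (iv), and Steps 1
and 2, there is an absolute constant $C_2$, independent of the choice of
$R_1\ge R_0$, such that $\|A_k\|\le R_k+C_2$ for all $k$, and
\[
 \min\{\|A_kf\|,\|A_k^*f\|\}\ge(R_{k-1}-C_2)\|f\|,\qquad f\in\sH_k,\quad k\ge2.
\]
Fix $R_1>C_2$. It follows that for $m>0$ the operator $A_k-\lambda$ has an inverse
of norm at most $1/m$ whenever
\begin{equation}\label{outside}
 |\lambda|\ge R_k+C_2+m,\qquad\text{or}\qquad
 k\ge2\ \text{ and }\ |\lambda|\le R_{k-1}-C_2-m.
\end{equation}

\emph{Step 4: the index radii.} Assume that $j(A_k-\lambda)>r>2C_2$. By
Lemma~\ref{index}\,(iii) the disc with centre $\lambda$ and radius $r$ is contained
in the spectrum of $A_k$. Hence Step~3 gives
\[
 |\lambda|\le R_k+C_2-r,\qquad\text{and, if }k\ge2,\qquad
 |\lambda|\ge R_{k-1}-C_2+r.
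\]
Consequently \eqref{outside} holds with $m=r-2C_2$ for every index $l\ne k$ in place
of $k$. By Lemma~\ref{index}\,(iv) and (iii),
\[
 r-2C_2\le j\Bigl(\bigoplus_lA_l-\lambda\Bigr)\le j(A-\lambda)+\|B\|\le C.
\]
This shows that $\iota(A_k)\le C$.
\end{proof}

The unbounded form of Lin's theorem is now immediate.

\begin{theorem}\label{lin}
Let $A$ be a closed domain tight relation in a Hilbert space $\sH$. Then
\[
 d(A)\le C\bigl(\delta(A)+\iota(A)\bigr).
\]
\end{theorem}

\begin{proof}
Let $\varepsilon=\delta(A)+\iota(A)$. If $\varepsilon=0$, then $A$ is normal, and if
$\varepsilon=\infty$, there is nothing to prove. Otherwise apply Theorem~\ref{KS} to
the components in Theorem~\ref{decomp}. This gives normal operators $N_k$ with
$\|A_k-N_k\|\le C\varepsilon$. The relation $\bigoplus N_k\hoplus A_{\rm mul}$ is
normal, and it differs from $A$ by an operator of norm at most $C\varepsilon$.
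\end{proof}

\section{Bounded perturbations of normal relations}\label{formula}

\subsection{A trace inequality for the self-commutator}

Let $A$ be a closed domain tight operator in $\sH$. Denote by $\mathcal D$ the real
linear space of all selfadjoint operators $D$ of finite rank with
$\ran D\subset\dom A$. For $D\in\mathcal D$ the commutator
\[
 [A,D]=AD-(A^*D)^*
\]
is an operator of finite rank which extends $AD-DA$. If
$D=\sum_kt_k(\cdot,f_k)f_k$ with $t_k\in\dR$ and $f_k\in\dom A$, put
\[
 \Phi_A(D)=\sum_kt_k\bigl(\|Af_k\|^2-\|A^*f_k\|^2\bigr).
\]
This is a well-defined linear functional on $\mathcal D$, which gives a meaning to
$\tr(D(A^*A-AA^*))$. Define $\kappa(A)\in[0,\infty]$ as the infimum of all
$\varepsilon>0$ such that
\begin{equation}\label{kappa}
 |\Phi_A(D)|\le\varepsilon\,\|[A,D]\|_1+\varepsilon^2\|D\|_1,\qquad D\in\mathcal D.
\end{equation}
Clearly $\kappa(A)\le\delta(A)$.

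\begin{lemma}\label{dual}
Let $A$ be a closed domain tight operator in $\sH$.
\begin{enumerate}
\item If $B\in\bB(\sH)$ and $A-B$ is normal, then $\kappa(A)\le2\|B\|$.
\item If $\kappa(A)<\varepsilon<\infty$, then there is $B\in\bB(\sH)$ with
$\|B\|\le\varepsilon/2$ and $\delta(A-B)\le2\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $D=(\cdot,f)f$ and $B\in\bB(\sH)$ one has
$\tr(B^*[A,D])=(Af,Bf)-(B^*f,A^*f)$. By linearity it follows that
\begin{equation}\label{expand}
 \Phi_{A-B}(D)=\Phi_A(D)-2\RE\tr(B^*[A,D])+\Phi_B(D),\qquad D\in\mathcal D.
\end{equation}
Observe that $|\Phi_B(D)|\le\|B\|^2\|D\|_1$.

(i) In this case the left side of \eqref{expand} vanishes. Hence \eqref{kappa} holds
with $\varepsilon=2\|B\|$.

(ii) Provide the space of pairs $\{U,V\}$ of trace class operators with the norm
$\varepsilon\|U\|_1+\varepsilon^2\|V\|_1$. By \eqref{kappa}, the mapping
$\{[A,D],D\}\mapsto\Phi_A(D)$ is a real linear functional of norm at most $1$ on a real
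subspace. By the Hahn--Banach theorem there are $B,L\in\bB(\sH)$ with
$2\|B\|\le\varepsilon$ and $\|L\|\le\varepsilon^2$, such that
\[
 \Phi_A(D)=2\RE\tr(B^*[A,D])+\RE\tr(LD),\qquad D\in\mathcal D.
\]
Now \eqref{expand} gives $|\Phi_{A-B}(D)|\le\frac54\varepsilon^2\|D\|_1$. It remains to
take $D$ of rank one.
\end{proof}

\subsection{The distance to normal relations}

\begin{theorem}\label{main}
Let $A$ be a closed domain tight relation in a Hilbert space $\sH$. Then
\[
 \max\bigl\{\tfrac12\kappa(A),\iota(A)\bigr\}\le d(A)
 \le C\bigl(\kappa(A)+\iota(A)\bigr).
\]
\end{theorem}

\begin{proof}
The first inequality follows from Lemma~\ref{dual}\,(i) and \eqref{iotalip}, since the
index radius of a normal operator is zero. For the second one let
$\kappa(A)<\varepsilon<\infty$ and choose $B$ as in Lemma~\ref{dual}\,(ii). By
Theorem~\ref{lin} and \eqref{iotalip},
\[
 d(A)\le\|B\|+C\bigl(\delta(A-B)+\iota(A-B)\bigr)\le C\bigl(\varepsilon+\iota(A)\bigr).
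\]
Now let $\varepsilon$ decrease to $\kappa(A)$.
\end{proof}

\begin{corollary}
Let $A$ be a relation in a Hilbert space $\sH$. Then the following statements are
equivalent:
\begin{enumerate}
\item $A=N+B$ with a normal relation $N$ and $B\in\bB(\sH)$;
\item $A$ is closed and domain tight, $\kappa(A)<\infty$, and $\iota(A)<\infty$.
\end{enumerate}
\end{corollary}

When the domain is compactly embedded, the index radius reduces to a single integer, and
the operator in Example~\ref{creation} accounts for the whole obstruction.

\begin{corollary}\label{discrete}
Let $A$ be a closed domain tight operator in $\sH$ with $\kappa(A)<\infty$, and assume that
$\dom A$, with the graph norm, is compactly embedded in $\sH$. Then $A$ is a Fredholm
operator, and $d(A)<\infty$ if and only if $\ind A=0$. If $\ind A=k\ne0$, then the
orthogonal sum of $A$ and $|k|$ copies of $A_+$ (for $k>0$) or of $A_+^*$ (for $k<0$) is a
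bounded perturbation of a normal operator.
\end{corollary}

\begin{proof}
The graph norms of $A$ and $A^*$ are equivalent by the closed graph theorem. Hence
$n(A-\lambda,r)$ and $n((A-\lambda)^*,r)$ are finite for all $\lambda$ and $r$. So
$A-\lambda$ is Fredholm, with an index which does not depend on $\lambda$. By
Lemma~\ref{index}\,(ii), $\iota(A)=0$ if this index is zero, and $\iota(A)=\infty$
otherwise. Thus the first assertion follows from Theorem~\ref{main}. For the second one,
Lemma~\ref{dual}\,(ii) allows the assumption $\delta(A)<\infty$. Then the first assertion
applies to the orthogonal sum.
\end{proof}

\subsection{Cartesian decompositions}

For an operator $A$ the orthogonal sum of countably many copies of $A$ is denoted by
$A^{(\infty)}$.

\begin{corollary}\label{cart}
Let $A$ be a closed domain tight operator in $\sH$ with $\kappa(A)<\infty$. Then
\begin{enumerate}
\item $\frac12\kappa(A)\le d(A^{(\infty)})\le C\kappa(A)$;
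\item $\RE A$ and $\IM A$ are essentially selfadjoint;
\item there are strongly commuting selfadjoint operators $U$, $V$ and bounded selfadjoint
operators $B_1$, $B_2$ with
\[
 (\RE A)^{**}=U+B_1,\qquad(\IM A)^{**}=V+B_2,
\]
if and only if $\iota(A)<\infty$. In this case $B_1$ and $B_2$ may be chosen with norms at
most $C(\kappa(A)+\iota(A))$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $\varepsilon$ and $B$ be as in Lemma~\ref{dual}\,(ii) and put $S=(A-B)^{(\infty)}$.
This operator is closed and domain tight, with $\delta(S)\le2\varepsilon$. Let
$r>2\varepsilon$. If $n(S-\lambda,r)$ is finite, then it is zero, because the multiplicity
is infinite. Then $\|(S-\lambda)f\|\ge r\|f\|$, and so
$\|(S-\lambda)^*f\|^2\ge(r^2-4\varepsilon^2)\|f\|^2$, for all $f\in\dom S$. Hence both kernels
are trivial. The same applies to the adjoint, and therefore $\iota(S)\le2\varepsilon$.
Theorem~\ref{lin} gives $d(A^{(\infty)})\le C\varepsilon$. The lower bound follows from
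$\kappa(A)\le\kappa(A^{(\infty)})$.

(ii) The real and imaginary parts of a normal operator are essentially selfadjoint on its
domain. By (i) the same holds for $A^{(\infty)}$. A defect vector of $\RE A$ or $\IM A$ would
produce one for the corresponding part of $A^{(\infty)}$.

(iii) If $A=N+B$ with $N$ normal, take $U=(\RE N)^{**}$, $V=(\IM N)^{**}$, $B_1=\RE B$, and
$B_2=\IM B$. Conversely, given $U,V,B_1,B_2$, put $N=U+\I V$ and $B=B_1+\I B_2$. Then $N$ is
normal, $A-B\subset N$, and $(A-B)^*\subset N^*$, so that $A-B=N$. Now apply
Theorem~\ref{main}.
\end{proof}

For $A=A_+$ part (i) is the theorem of Haagerup and R{\o}rdam mentioned in
Example~\ref{creation}.

\subsection{Some examples}

\begin{example}
Neither of the two numbers in Theorem~\ref{main} can be omitted. For the creation operator
$\kappa(A_+)\le1$ and $\iota(A_+)=\infty$. Next let $T$ be an invertible matrix which is not
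normal, and let $A=\bigoplus_{k\ge1}kT$. Then $A$ is closed and domain tight. The kernels of
$A-\lambda$ and its adjoint have equal dimensions, so that $\iota(A)=0$. However,
$\kappa(A)\ge k\,\kappa(T)$ for all $k$, so that $\kappa(A)=\infty$.
\end{example}

\begin{example}
For a matrix $A$ Theorem~\ref{main} reads $\frac12\kappa(A)\le d(A)\le C\kappa(A)$, with $C$
independent of the dimension. By the proof of Lemma~\ref{dual}, the inequality \eqref{kappa}
holds if and only if there is a matrix $B$ with
\[
 \|B\|\le\varepsilon/2,\qquad
 \bigl\|[A^*,A]-[A^*,B]-[B^*,A]\bigr\|\le\varepsilon^2.
\]
These are convex constraints on $B$. The number $\delta(A)$ does not have this two-sided
property. Indeed, for $A=\bigl(\begin{smallmatrix}0&1\\0&t\end{smallmatrix}\bigr)$, $t>0$, one
has $d(A)\le1$, whereas $\delta(A)=(1+t^2)^{1/4}$.
\end{example}

\section{Compact perturbations of normal relations}\label{compact}

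The passage from norm estimates to compact perturbations goes through quasidiagonality, as in
the bounded case \cite{BD}, \cite{FR2}. The first step adapts Arveson's convexity argument for
quasicentral approximate units \cite{Ar}.

\subsection{Reduction of the self-commutator}

\begin{lemma}\label{small}
Let $A$ be a closed domain tight operator in $\sH$ with a compact self-commutator $K$, and let
$\varepsilon>0$. Then there is $L\in\bB(\sH)$ of finite rank with $\delta(A-L)\le\varepsilon$.
\end{lemma}

\begin{proof}
Put $T=A^*A$ and $T_*=AA^*$. Let $\mathcal E$ be the convex set of all operators $E$ of finite
rank with $0\le E\le I$ and $\ran E\subset\dom T=\dom T_*$. The affine mapping
\[
 \Lambda(E)=\bigl\{K(I-E),\ [A^*,E],\ A[A^*,E]\bigr\},\qquad E\in\mathcal E,
\]
takes its values in the triples of compact operators. It will be shown that $0$ belongs to the
norm closure of $\Lambda(\mathcal E)$. By convexity it suffices to show that $0$ belongs to the
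closure in the topology defined by the trace class.

For $s>0$ let $G=(I+sT)^{-1}$ and $G_*=(I+sT_*)^{-1}$. The operators $AG$, $A^*G$, $T_*G$ are
bounded, and $(AG)^*=A^*G_*$. Let $\Pi_n$ be orthogonal projections of finite rank which increase
to $I$. Then $G\Pi_nG\in\mathcal E$, and $\Lambda(G\Pi_nG)$ converges boundedly and strongly to
\begin{equation}\label{triple}
 \bigl\{K(I-G^2),\ A^*(G^2-G_*^2),\ T_*(G^2-G_*^2)\bigr\}.
\end{equation}
Since $G-G_*=-sG_*KG$ and $K$ is compact, the operator $T_*(G-G_*)=-(I-G_*)KG$ tends to $0$ in norm
as $s\to0$. In view of
\[
 G^2-G_*^2=(G-G_*)G+G_*(G-G_*)\quad\text{and}\quad\|A^*f\|^2=(T_*f,f),
\]
the triple \eqref{triple} tends to $0$ in norm as $s\to0$. This proves the claim.

Now let $E\in\mathcal E$ and put $L=AE$, $F=I-E$, $J=[A^*,E]$. For $f\in\dom A$ one has
$(A-L)f=AFf$, $(A-L)^*f=FA^*f$, and $A^*Ff=FA^*f-Jf$. Therefore
\[
 \|(A-L)f\|^2-\|(A-L)^*f\|^2=(KFf,Ff)-2\RE(f,AFJf)+\|Jf\|^2.
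\]
Since $AFJ=FAJ+J^*J$, it follows that
\[
 \delta(A-L)^2\le\|KF\|+2\|AJ\|+3\|J\|^2.
\]
The right side is as small as desired for a suitable $E$.
\end{proof}

\subsection{Decomposition into a normal and a compact part}

\begin{theorem}\label{bdf}
Let $A$ be a closed domain tight relation in a Hilbert space $\sH$ with a compact self-commutator.
Then the following statements are equivalent:
\begin{enumerate}
\item $A=N+B$ with a normal relation $N$ and a compact operator $B$;
\item $\ind(A_{\rm op}-\lambda)=0$ whenever $A_{\rm op}-\lambda$ is semi-Fredholm, i.e., $\iota(A)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
It may be assumed that $A$ is an operator and that $\dim\sH=\infty$.

(i) $\Longrightarrow$ (ii) Condition (ii) holds for normal operators and is stable under compact
perturbations.

(ii) $\Longrightarrow$ (i) It will first be shown that for every finite-dimensional $\sL\subset\dom A$
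and every $\eta>0$ there is an orthogonal projection $\Pi$ of finite rank with
\begin{equation}\label{qd}
 \sL\subset\ran\Pi\subset\dom A,\qquad\|[A,\Pi]\|\le\eta.
\end{equation}
By Lemma~\ref{small}, the stability of (ii), and Theorem~\ref{lin}, one has $A=N'+B'+L$ with $N'$
normal, $\|B'\|\le\eta/4$, and $L$ of finite rank. After composing $N'$ with a function which rounds to
a fine lattice, it may be assumed that $N'$ has an orthonormal basis of eigenvectors. Let $\Pi_n$ be the
projection onto the span of the first $n$ of them. Then $\limsup_n\|[A,\Pi_n]\|\le\eta/2$, and
$\Pi_nf\to f$ in the graph norms of $A$ and $A^*$ for $f\in\dom A$. Let $P_\sL$ and $P_n$ be the
projections onto $\sL$ and $\Pi_n\sL$. It follows that $\|[A,P_\sL-P_n]\|\to0$. The range of $\Pi_n-P_n$
is orthogonal to $\sL$. Hence $\Pi=P_\sL+\Pi_n-P_n$ is a projection, and it satisfies \eqref{qd} for
large $n$.

The graph of $A$ is separable. So by \eqref{qd} there are increasing projections $P_k$, $k\ge1$, of finite
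rank with $\|[A,P_k]\|\le2^{-k}$, whose ranges together form a core for $A$. Put $P_0=0$,
$Q_k=P_k-P_{k-1}$, and $A_k=Q_kA|_{\ran Q_k}$. Then
\[
 A=\bigoplus_kA_k+B,\qquad
 B=\sum_k\bigl((I-P_k)AQ_k+Q_kA(I-P_k)\bigr),
\]
where the series converges in norm, so that $B$ is compact. As the self-commutator of $A$ is also compact,
the identity \eqref{blockcomm} shows that $\delta(A_k)\to0$. By Theorem~\ref{KS} there are normal matrices
$N_k$ with $\|A_k-N_k\|\to0$. Then $A$ is a compact perturbation of $\bigoplus N_k$.
\end{proof}

\section{Compressions of normal operators and localized bases}\label{wannier}

\subsection{Exponentially localized projections}

Let $X_1$ and $X_2$ be strongly commuting selfadjoint operators in $\sH$, and let $Z=X_1+\I X_2$. Identify
$\dR^2$ with $\dC$ and put $\Gamma=\dZ+\I\dZ$. For $\gamma\in\Gamma$ let $\chi_\gamma$ be the spectral
projection of $Z$ for the square $\gamma+[0,1)^2$. An orthogonal projection $P$ is said to be
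\textit{exponentially localized} if for some $\alpha>0$
\begin{equation}\label{exploc}
 \|\chi_\gamma P\chi_{\gamma'}\|_2\le Ce^{-\alpha|\gamma-\gamma'|},\qquad\gamma,\gamma'\in\Gamma.
\end{equation}
In this section constants may depend on $P$. The condition \eqref{exploc} holds for every projection in
$L^2(\dR^2;\dC^m)$ or $\ell^2(\dZ^2;\dC^m)$ whose kernel is bounded by $Ce^{-\alpha|x-y|}$. It is preserved
under finite orthogonal sums.

Write $\xi X=\xi_1X_1+\xi_2X_2$ for $\xi\in\dR^2$. By \eqref{exploc} and the Schur test, the function
\[
 P(\xi)=e^{\I\xi X}Pe^{-\I\xi X}
\]
extends holomorphically to a neighbourhood of $0$ in $\dC^2$. In particular, $P$ leaves $\dom X_l$ invariant
and $[X_l,P]$ is bounded, $l=1,2$. Thus $Z$ differs by a bounded operator from its block diagonal part with
respect to $P$. Consequently the compression
\[
 A_P=PZ|_{\ran P\,\cap\,\dom Z}
\]
is a closed operator in $\ran P$, whose adjoint is the compression of $Z^*$. So $A_P$ is domain tight. For
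$f\in\dom A_P$,
\[
 \|A_Pf\|^2-\|A_P^*f\|^2=\|(I-P)Z^*f\|^2-\|(I-P)Zf\|^2=(K_Pf,f),
\]
where
\[
 K_P=2\I\,P\bigl[[X_1,P],[X_2,P]\bigr]P\in\bB(\sH).
\]
Hence $\delta(A_P)<\infty$. By \eqref{exploc} the operator $P(I+|Z|)^{-1}$ is compact, so that $\dom A_P$ is
compactly embedded in $\ran P$. Therefore Corollary~\ref{discrete} applies to $A_P$.

Let $\chi^L$ be the spectral projection of $Z$ for $[-L,L)^2$. The \textit{Chern marker} of $P$ is
\[
 \Ch(P)=\lim_{L\to\infty}\frac{2\pi\I}{4L^2}
 \tr\bigl(\chi^LP\bigl[[X_1,P],[X_2,P]\bigr]P\chi^L\bigr)
 =\lim_{L\to\infty}\frac{\pi}{4L^2}\tr(\chi^LK_P\chi^L),
\]
provided that the limit exists; cf.\ \cite{MMP}. An orthonormal basis $(w_j)$ of $\ran P$, together with centres
$\gamma_j\in\Gamma$, is called an \textit{exponentially localized Wannier basis} if
\[
 \sup_j\bigl\|e^{a|Z-\gamma_j|}w_j\bigr\|<\infty
\]
for some $a>0$. It is called an \textit{$s$-localized Wannier basis}, $s\ge1$, if
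\[
 \sup_j\bigl\|(I+|Z-\gamma_j|)^sw_j\bigr\|<\infty.
\]
In either case the number of indices $j$ with $\gamma_j=\gamma$ is bounded uniformly in $\gamma$. Indeed, if $\chi$
is the spectral projection for a disc about $\gamma$ of a sufficiently large fixed radius, then
$\|\chi w_j\|^2\ge1/2$ for each such $j$, while $\sum_j\|\chi w_j\|^2=\|\chi P\|_2^2\le C$.

\begin{example}\label{landau}
Let $P_+$ be the projection in $L^2(\dC)$ onto the lowest Landau level, that is, onto the functions
$h(z)e^{-|z|^2/2}$ with $h$ entire. Its kernel has the modulus $\pi^{-1}e^{-|z-w|^2/2}$. The compression $A_{P_+}$ is
the creation operator $A_+$, so that $K_{P_+}=P_+$. Hence $\Ch(P_+)=1$ and $\ind A_{P_+}=-1$. For the complex conjugate
projection $P_-$ one has $\Ch(P_-)=-1$ and $\ind A_{P_-}=1$.
\end{example}

\subsection{Construction of a localized basis}

The eigenvectors of a normal approximant of $A_P$ have uniformly bounded second moments. They will now be improved by
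smoothing and orthonormalization. The use of complex deformations goes back to Combes and Thomas \cite{CT}.

\begin{proposition}\label{build}
Let $P$ be exponentially localized and let $d(A_P)<\infty$. Then $\ran P$ has an exponentially localized Wannier basis.
\end{proposition}

\begin{proof}
Let $M=M_1+\I M_2$ be a normal operator in $\ran P$ which differs from $A_P$ by a bounded operator. After rounding, it may
be assumed that $M$ has an orthonormal basis of eigenvectors $v_j$ with eigenvalues $\gamma_j\in\Gamma$. Let
$W:\ran P\to\sH$ be the inclusion. The operators $ZW-WM$ and $Z^*W-WM^*$ are bounded on $\dom M$, and hence so are
$X_lW-WM_l$, $l=1,2$. For a bounded operator $Y:\ran P\to\sH$ put
\[
 Y(\xi)=e^{\I\xi X}Ye^{-\I\xi M},\qquad\xi\in\dR^2.
\]
Differentiation on the span of the vectors $v_j$ gives $\|W(\xi)-W\|\le C|\xi|$. Therefore, if $\rho$ is a centred
Gaussian probability density on $\dR^2$ of sufficiently small variance, the strong integral
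$W'=\int\rho(\xi)W(\xi)\,d\xi$ satisfies $\|W'-W\|\le1/4$. Moreover,
\[
 W'(\eta)=\int\rho(\xi-\eta)W(\xi)\,d\xi
\]
extends to an entire function of $\eta\in\dC^2$.

Put $V=PW'$. Then $\|V-W\|\le1/4$. So $V$ maps $\ran P$ bijectively onto itself, and $\|V^*V-I\|\le9/16$. Thus
$\Omega=V(V^*V)^{-1/2}$ is an isometry onto $\ran P$, and the vectors $w_j=\Omega v_j$ form an orthonormal basis of
$\ran P$. The function $V(\xi)=P(\xi)W'(\xi)$ is holomorphic near $0\in\dC^2$. By the binomial series, so is
\[
 \Omega(\xi)=V(\xi)\bigl(V(\bar\xi)^*V(\xi)\bigr)^{-1/2}.
\]
Write $\gamma_j=\gamma_{j1}+\I\gamma_{j2}$. Taking $\xi=(t,0)$ and $\xi=(0,t)$ in $\Omega(\xi)v_j$, one sees that the
functions
\[
 t\mapsto e^{\I t(X_l-\gamma_{jl})}w_j,\qquad l=1,2,
\]
extend holomorphically to a disc $|t|<r$, with $r$ and with a bound which are independent of $j$. By Cauchy's estimates,
$\|(X_l-\gamma_{jl})^nw_j\|\le Cn!\,r^{-n}$ for all $n$. Hence $\|e^{r|X_l-\gamma_{jl}|/2}w_j\|\le C$, and the basis is
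exponentially localized with $a=r/4$.
\end{proof}

The next lemma is a special case of results in \cite{MMP}, \cite{LS}. A short proof is given, since it is needed for
orthogonal sums.

\begin{lemma}\label{zero}
Let $P$ be exponentially localized and let $\ran P$ have an exponentially localized Wannier basis. Then $\Ch(P)=0$.
\end{lemma}

\begin{proof}
Let $J_L$ be the set of all $j$ with $\gamma_j\in[-L,L)^2$, and let $d_j$ be the distance from $\gamma_j$ to the boundary of
this square. The centres have bounded multiplicity, so that $\sum_je^{-bd_j}=O(L)$ for each $b>0$. One has
$\|\chi^Lw_j-w_j\|\le Ce^{-ad_j}$ for $j\in J_L$, and $\|\chi^Lw_j\|\le Ce^{-ad_j}$ for $j\notin J_L$. Therefore
\[
 \tr(\chi^LK_P\chi^L)=\sum_j(\chi^Lw_j,K_Pw_j)=\sum_{j\in J_L}(K_Pw_j,w_j)+O(L).
\]
With $a_{kj}=(Zw_j,w_k)$ Parseval's identity gives
\[
 (K_Pw_j,w_j)=\sum_k\bigl(|a_{kj}|^2-|a_{jk}|^2\bigr).
\]
In the sum over $j\in J_L$ the terms with $k\in J_L$ cancel. For $k\ne j$ one has $a_{kj}=((Z-\gamma_j)w_j,w_k)$, and hence
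$|a_{kj}|\le Ce^{-a|\gamma_j-\gamma_k|/4}$. Thus the terms with $k\notin J_L$ contribute $O(L)$.
\end{proof}

\subsection{The localization dichotomy}

\begin{theorem}\label{dich}
Let $P$ be an exponentially localized projection. Then the Chern marker of $P$ exists and
\begin{equation}\label{chern}
 \Ch(P)=-\ind A_P.
\end{equation}
Moreover, the following statements are equivalent:
\begin{enumerate}
\item $\Ch(P)=0$;
\item $A_P$ is a bounded perturbation of a normal operator;
\item $\ran P$ has an exponentially localized Wannier basis.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $k=\ind A_P$. Let $P'$ be the orthogonal sum of $P$ and $|k|$ copies of $P_+$ if $k\ge0$, or of $P_-$ if $k<0$; see
Example~\ref{landau}. Then $\ind A_{P'}=0$. By Corollary~\ref{discrete}, Proposition~\ref{build}, and Lemma~\ref{zero} it
follows that $\Ch(P')=0$. The traces in the definition of the marker are additive, and the added summands contribute $k$. Hence
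$\Ch(P)$ exists and equals $-k$.

(i) $\Longrightarrow$ (ii) This follows from \eqref{chern} and Corollary~\ref{discrete}.

(ii) $\Longrightarrow$ (iii) This is Proposition~\ref{build}.

(iii) $\Longrightarrow$ (i) This is Lemma~\ref{zero}.
\end{proof}

\begin{remark}
Index formulas of the type \eqref{chern} are well known in the theory of the quantum Hall effect; see \cite{ASS}, \cite{BES}.
The new part of Theorem~\ref{dich} is that the vanishing of this one integer produces the basis.
\end{remark}

Lu and Stubbs \cite{LS} proved the following: if $P$ is a projection in $L^2(\dR^2)$ with a kernel bounded by
$Ce^{-\alpha|x-y|}$, and if $\ran P$ has an $s$-localized Wannier basis for some $s>1$, then $\Ch(P)=0$. In combination with
Theorem~\ref{dich} this gives the following form of the dichotomy.

\begin{corollary}\label{full}
Let $P$ be an orthogonal projection in $L^2(\dR^2)$ with a kernel bounded by $Ce^{-\alpha|x-y|}$, $\alpha>0$, and let $s>1$.
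Then the following statements are equivalent:
\begin{enumerate}
\item $\ran P$ has an exponentially localized Wannier basis;
\item $\ran P$ has an $s$-localized Wannier basis;
\item $\Ch(P)=0$.
\end{enumerate}
\end{corollary}

The last example shows that the value $s=1$ cannot be admitted in Corollary~\ref{full}.

\begin{example}
Bourgain \cite{Bo} constructed an orthonormal basis of $L^2(\dR)$ such that the variances of its elements, and of their Fourier
transforms, are uniformly bounded. Under the Bargmann transform the operators of position and momentum become multiples of the
closures of $\RE A_+$ and $\IM A_+$. Thus one obtains an orthonormal basis $(w_j)$ of $\ran P_+$ and points $\gamma_j\in\Gamma$ with
$\sup_j\|(A_+-\gamma_j)w_j\|<\infty$. Since $A_+$ is a restriction of $Z$, this is a $1$-localized Wannier basis. Nevertheless
$\Ch(P_+)=1$.
\end{example}

\end{document}
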